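\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\calclayout

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ot}{\otimes}
\newcommand{\rarrow}{\longrightarrow}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbb R Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\dBr}{dBr}

\newcommand{\sD}{\mathsf D}
\newcommand{\Dfg}{\mathsf D_{\mathsf{fg}}}
\newcommand{\Hot}{\mathsf{Hot}}
\newcommand{\co}{{\mathsf{co}}}
\newcommand{\ctr}{{\mathsf{ctr}}}
\newcommand{\sictr}{{\mathsf{sictr}}}
\newcommand{\inj}{{\mathsf{inj}}}
\newcommand{\modl}{\text{--}\mathsf{mod}}
\newcommand{\modr}{\mathsf{mod}\text{--}}
\newcommand{\rop}{{\mathrm{op}}}
\newcommand{\et}{{\text{\rm\'et}}}

\newcommand{\boZ}{\mathbb Z}
\newcommand{\boQ}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
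\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\Q}{\mathfrak Q}

\newcommand{\Section}[1]{\bigskip\section{#1}\medskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Twisted dualizing complexes \\ and Gorenstein formal fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 A twisted dualizing complex over a commutative Noetherian ring is
a finite complex of injective modules with finitely generated
cohomology and full support; no homothety condition is imposed.
 We prove that a ring of finite Krull dimension has such a complex
if and only if its formal fibers are Gorenstein and each of its
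quotient domains is Gorenstein on a nonempty open set.
 The endomorphisms of the complex form a derived Azumaya algebra,
whose Brauer class is the only further obstruction to the existence of
a dualizing complex.
 In particular, a Henselian local ring has a dualizing complex exactly
when its formal fibers are Gorenstein.
 Grothendieck duality and the equivalence between the coderived and
contraderived categories extend, in a twisted form, to all these rings.
 The same two conditions are necessary and sufficient for the Gorenstein
injective modules over all module-finite algebras to be preserved by
direct sums, or by localizations.
 Both properties fail over a one-dimensional Cohen--Macaulay local ring.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
\medskip

\subsection{{}}
 Let $R$ be a commutative Noetherian ring.
 A \emph{dualizing complex} $D$ for $R$ is defined by three conditions,
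which we number as in~\cite{Pps}:
\begin{enumerate}
\item[(i)] $D$ is a finite complex of injective $R$-modules;
\item[(ii)] the cohomology modules of $D$ are finitely generated;
\item[(iii)] the homothety map $R\rarrow\Hom_R(D,D)$ is
a quasi-isomorphism.
\end{enumerate}
 Such a complex provides Grothendieck's duality~\cite[Chapter~V]{Har}
\begin{equation} \label{grothendieck}
 \Dfg(R)^\rop\simeq\Dfg(R)
\end{equation}
on the bounded derived category of finitely generated modules.
 It also provides the covariant duality of Iyengar and
Krause~\cite{IK}, which in the language of~\cite{Pfp,Pps} is
an equivalence between the coderived and the contraderived category,
\begin{equation} \label{iyengar-krause}
 \sD^\co(R\modl)\simeq\sD^\ctr(R\modl).
\end{equation}

 Many rings have no dualizing complex.
 Positselski~\cite{Pps} showed what survives of~\eqref{iyengar-krause}
without the condition~(i): a \emph{pseudo-dualizing} complex induces
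an equivalence between certain quotients of the two sides.
 We ask the complementary question.
 For which rings do the dualities themselves hold, and what
exactly prevents a dualizing complex from existing?

\subsection{{}} \label{introd-earlier}
 Two necessary conditions are classical
(see~\cite[Section~V.10]{Har} and~\cite{Sh}):
\begin{enumerate}
\item[(G1)] for every prime ideal $\p$, the homomorphism
$R_\p\rarrow\widehat{R_\p}$ has Gorenstein fibers;
\item[(G2)] for every prime ideal $\p$, there is $s\notin\p$ such that
the ring $(R/\p)[s^{-1}]$ is Gorenstein.
\end{enumerate}
 We call a ring satisfying~(G1--G2) \emph{quasi-acceptable}, after
the acceptable rings of Sharp~\cite{Sh}.
 Every quasi-excellent ring is quasi-acceptable.

 These conditions are not sufficient, even for local rings; see
the examples of Ogoma~\cite{Ogo} and Weston~\cite{Wes}.
 Kawasaki~\cite{Kaw} proved that a ring has a dualizing complex if and
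only if it is a quotient of a Gorenstein ring of finite Krull dimension.
 This settled a conjecture of Sharp, but the criterion is not
an intrinsic one.

 The closest earlier results go in two directions.
 Hinich~\cite{Hin} constructed dualizing complexes over local rings with
the Artin approximation property, a class that includes the excellent
Henselian rings.
 Lyu~\cite{Lyu} gave another proof and treated the \'etale-local
existence over quasi-excellent rings.
 These arguments require regular formal fibers.
 In the other direction, Fossum, Foxby, Griffith, and Reiten~\cite{FFGR}
considered a Cohen--Macaulay local ring that is \emph{assumed} to have
a Gorenstein module.
 They showed that the endomorphism ring of this module is an Azumaya
algebra, and that a canonical module appears after an \'etale extension.

\subsection{{}}
 Our approach is to keep the conditions~(i--ii) and give up~(iii).
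 A \emph{twisted dualizing complex} for $R$ is a complex $C$
satisfying~(i--ii) such that $C_\p$ is not acyclic for any prime~$\p$.

 The main result of this paper is that, for a commutative Noetherian
ring $R$ of finite Krull dimension, the following conditions are
equivalent:
\begin{enumerate}
\item[(a)] $R$ is quasi-acceptable;
\item[(b)] $R$ has a twisted dualizing complex;
\item[(c)] some faithfully flat \'etale $R$-algebra has a dualizing
complex;
\item[(d)] there is an $R$-linear triangulated equivalence
$\Dfg(R)^\rop\simeq\Dfg(E)$ for some derived Azumaya $R$-algebra~$E$;
\item[(e)] over every module-finite commutative $R$-algebra, direct sums
of Gorenstein injective modules are Gorenstein injective;
\item[(f)] over every module-finite commutative $R$-algebra,
localizations of Gorenstein injective modules are Gorenstein injective.
\end{enumerate}
 The equivalence of~(a) and~(b) is Theorem~\ref{existence-thm}, which we
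prove for arbitrary Noetherian schemes.
 For~(c), (d), and~(e--f), see Corollary~\ref{etale-cor},
Corollary~\ref{duality-cor}, and Theorem~\ref{gorenstein-thm}.

\subsection{{}}
 The algebra in~(d) is $E=\Hom_R(C,C)$.
 Its Morita class does not depend on~$C$, so by a theorem of
To\"en~\cite{To} it defines a canonical element
$$
 \beta(R)\in H^1_\et(\Spec R,\boZ)\times H^2_\et(\Spec R,\Gm).
$$
 We obtain an intrinsic answer to the existence problem
(Theorem~\ref{obstruction-thm}): \emph{a ring $R$ has a dualizing
complex if and only if it has finite Krull dimension, satisfies
\textup{(G1--G2)}, and $\beta(R)=0$.}
 For a Henselian local ring, this reduces to the single condition that
the formal fibers be Gorenstein (Corollary~\ref{henselian-cor}).

 Whether or not $\beta(R)$ vanishes, the equivalence~\eqref{iyengar-krause}
holds in the form
$$
 \sD^\co(R\modl)\simeq\sD^\sictr_R(\modr E),
$$
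with a semicontraderived category of DG-modules on the right-hand side
(Theorem~\ref{covariant-thm}).
 In particular, both dualities are available over every excellent ring
of finite Krull dimension.

\subsection{{}}
 The conditions~(e--f) concern a problem in Gorenstein homological
algebra.
 Over a ring with a dualizing complex, Gorenstein injective modules are
preserved by localizations and filtered inductive limits.
 Christensen, Frankild, and Holm~\cite{CFH} proved this using the Bass
class of the dualizing complex (cf.~\cite[Corollary~10.2]{Pps}).
 It has been an open question whether the dualizing complex is needed;
see Enochs and Iacob~\cite{EI} and Iacob~\cite{Iac}.

 We show that quasi-acceptability is enough.
 Conversely, if $R$ is not quasi-acceptable, then both assertions fail
over $R[x,y]/(x,y)^2$.
 So they fail over a one-dimensional Cohen--Macaulay local ring
(Example~\ref{counterexample}).

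\subsection{{}}
 Let us indicate how the twisted dualizing complex is constructed.
 We start from a module that is injective at the generic points, and
shrink its locus of infinite injective dimension by Noetherian induction.
 At a generic point of this locus we pass to the completion, where
a dualizing complex exists.
 It turns the problem into that of extending a perfect complex across
the closed point.
 By a theorem of Thomason and Trobaugh~\cite{TT}, this is possible after
replacing $M$ with $M\oplus M[-1]$.
 The correction term has finite length, so it descends from
the completion.
 The doubling is the reason why the condition~(iii) is lost, and why
no approximation theorem is needed.

\Section{Complexes of Finite Injective Dimension}

 All rings other than DG-algebras are commutative and Noetherian.
 We denote by $\Dfg(R)\subset\sD(R\modl)$ the full subcategory of
complexes with finitely generated total cohomology.
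 A finite complex in $\Dfg(R)$ has a quasi-isomorphic subcomplex of
finitely generated modules.
 For a Noetherian scheme $X$, we denote by $\Dfg(X)$ the derived
category of complexes of quasi-coherent sheaves with coherent total
cohomology.
 The definition of quasi-acceptability is Zariski local, so it
makes sense for~$X$.

 We use the following standard facts about a local ring $(R,\m,k)$ and
a complex $M\in\Dfg(R)$; see~\cite{CFoH} and~\cite[Chapter~V]{Har}.
\begin{itemize}
\item If $M\ne0$, then $\Ext^*_R(k,M)\ne0$.
 The complex $M$ has finite injective dimension if and only if
$\Ext_R^i(k,M)=0$ for $i\gg0$.
 In this case the injective dimension is at most
$\dim R+\sup\{i\mid H^i(M)\ne0\}$, and all the localizations of $M$ have
finite injective dimension.
\item A complete local ring has a dualizing complex.
 If $D$ is a dualizing complex, then the anti-equivalence
$\RHom_R({-},D)$ of $\Dfg(R)$ commutes with localizations and interchanges
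perfect complexes with complexes of finite injective dimension.
 So every complex of the latter kind has the form $P\ot_RD$ with $P$
perfect.
\end{itemize}

 The next lemma is due to Foxby and Thorup~\cite{FT}.

\begin{lem} \label{flat-lemma}
 Let $(R,\m,k)\rarrow(S,\mathfrak n,l)$ be a flat local homomorphism and
$0\ne M\in\Dfg(R)$.
 Then $S\ot_RM$ has finite injective dimension over $S$ if and only if
$M$ has finite injective dimension over $R$ and the ring $S/\m S$ is
Gorenstein.
\end{lem}

\begin{proof}
 Put $\overline S=S/\m S$.
 By adjunction and flat base change,
$$
 \RHom_S(l,\,S\ot_RM)\simeq
 \RHom_{\overline S}(l,\ \overline S\ot_k\RHom_R(k,M)).
$$
 Hence $\Ext^*_S(l,\,S\ot_RM)\simeq
\Ext^*_{\overline S}(l,\overline S)\ot_k\Ext^*_R(k,M)$.
 Both factors are nonzero, so the product is bounded if and only if
both of them are.
\end{proof}

 The following lemma and proposition are versions for complexes of
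results of Takahashi~\cite{Tak} and Kimura~\cite{Kim}.

\begin{lem} \label{generic-lemma}
 Let $M\in\Dfg(R)$, and let $\p$ be a prime ideal such that $M_\p$ is
nonzero and has finite injective dimension.
 Then there is $s\notin\p$ with the following property.
 For any prime $\q\supset\p$ with $s\notin\q$, the complex $M_\q$ has
finite injective dimension if and only if the ring $(R/\p)_\q$ is
Gorenstein.
\end{lem}

\begin{proof}
 We may invert finitely many elements outside~$\p$.
 Put $\overline R=R/\p$, and let $K$ be the Koszul complex on $r$
generators of~$\p$.
 Its homology modules $H_i(K)$, \,$0\le i\le r$, are finitely generated
$\overline R$-modules, and $H_0(K)=\overline R$.
 Choose $m$ such that $\Ext^j_R(K,M)=0$ and
$\Ext^j_R(\overline R,M)_\p=0$ for all $j\ge m$.
 After inverting an element, all $H_i(K)$ are free over $\overline R$
and $\Ext^j_R(\overline R,M)=0$ for $m\le j\le m+r$.

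 We claim that $\Ext^j_R(\overline R,M)=0$ for all $j\ge m$.
 Let $j>m+r$, and consider the distinguished triangle
$K'\rarrow K\rarrow\overline R\rarrow K'[1]$.
 It shows that $\Ext^j_R(\overline R,M)$ is a quotient of
$\Ext_R^{j-1}(K',M)$.
 The complex $K'$ is an iterated extension of the objects $H_i(K)[i]$,
\,$1\le i\le r$.
 We have $\Ext_R^{j-1-i}(H_i(K),M)=0$ by induction, because
$m\le j-1-i<j$.
 The claim follows.

 Inverting one more element, we make the finitely many nonzero
$\overline R$-modules $\Ext^j_R(\overline R,M)$ free.
 Then $\RHom_R(\overline R,M)$ is a finite direct sum of shifts
of~$\overline R$.
 The sum is nonempty, since $M_\p\ne0$.
 It remains to use the isomorphism
$$
 \RHom_{R_\q}(k(\q),M_\q)\simeq
 \RHom_{\overline R_\q}(k(\q),\,\RHom_R(\overline R,M)_\q). \qedhere
$$
\end{proof}

 For $M\in\Dfg(X)$, denote by $\Inf(M)\subset X$ the set of points at
which the stalk of $M$ has infinite injective dimension.

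\begin{prop} \label{openness-prop}
 If $X$ satisfies~\textup{(G2)}, then\/ $\Inf(M)$ is closed for every
$M\in\Dfg(X)$.
\end{prop}

\begin{proof}
 We can assume that $X=\Spec R$.
 The complement of $\Inf(M)$ is stable under generization.
 If it contains a prime~$\p$, then it contains a nonempty open subset of
$V(\p)$.
 This is clear when $M_\p=0$, and otherwise it follows from~(G2) and
Lemma~\ref{generic-lemma}.
 Any subset with these two properties is open~\cite[Theorem~24.2]{Mat}.
\end{proof}

\begin{lem} \label{descent-lemma}
 Let $R\rarrow R'$ be a faithfully flat homomorphism with Gorenstein
fibers.
 If $R'$ is quasi-acceptable, then so is~$R$.
\end{lem}

\begin{proof}
 For flat local homomorphisms $A\rarrow A'\rarrow A''$, the closed fiber
of the composition is Gorenstein if and only if the closed fibers of both
maps are.
 This is Lemma~\ref{flat-lemma} for the map
$A'/\m_AA'\rarrow A''/\m_AA''$.

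 Given a prime $\p\subset R$, choose a prime $\p'\subset R'$ over it.
 The composition $R_\p\rarrow R'_{\p'}\rarrow\widehat{R'_{\p'}}$ has
Gorenstein fibers.
 It factors through the faithfully flat map
$\widehat{R_\p}\rarrow\widehat{R'_{\p'}}$, and~(G1) follows.

 The Gorenstein locus of $R'/\p R'$ is open by
Proposition~\ref{openness-prop}.
 By Lemma~\ref{flat-lemma}, it is the preimage of the Gorenstein locus
of $R/\p$.
 A faithfully flat morphism of affine schemes is a topological quotient
map, so the latter locus is open as well.
 It contains the generic point, and~(G2) follows.
\end{proof}

\Section{Existence Theorem}

 We begin with the local step of the construction.

\begin{lem} \label{local-lemma}
 Let $R$ be a local ring such that $R\rarrow\widehat R$ has Gorenstein
fibers.
 Let $M\in\Dfg(R)$ have finite injective dimension at all nonmaximal
primes.
 Then there is a complex $F$ with total cohomology of finite length and
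a morphism $F\rarrow M\oplus M[-1]$ in\/ $\Dfg(R)$ whose cone has finite
injective dimension.
\end{lem}

\begin{proof}
 Put $S=\widehat R$ and $\widehat M=S\ot_RM$.
 Let $U$ be the punctured spectrum of~$S$, and let $D$ be a dualizing
complex for~$S$.
 The points of $U$ lie over nonmaximal primes of~$R$.
 By Lemma~\ref{flat-lemma}, the complex $\widehat M$ has finite injective
dimension at all of them.
 Hence $N=\RHom_S(\widehat M,D)$ restricts to a perfect complex on~$U$.

 A perfect complex on $U$ extends to a perfect complex on $\Spec S$
whenever its class in $K_0(U)$ comes from $K_0(S)$
\cite[Key Proposition~5.2.2]{TT}.
 The class of $N'=N\oplus N[1]$ is zero.
 So there is a perfect complex $P_0$ over $S$ with an isomorphism
$P_0|_U\simeq N'|_U$.

 This isomorphism corresponds to a morphism
$P_0\rarrow\mathbb R\Gamma(U,\cO)\ot_S^{\mathbb L}N'$.
 The \v Cech complex computing $\mathbb R\Gamma(U,\cO)$ is the inductive
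limit of a sequence of truncated Koszul complexes~$Q_n$.
 They are perfect and restrict to $\cO_U$ on~$U$.
 As $P_0$ is compact, our morphism factors through $Q_n\ot_SN'$ for
some~$n$.
 Setting $P=\Hom_S(Q_n,P_0)$, we get a morphism $P\rarrow N'$ from
a perfect complex which is an isomorphism over~$U$.

 Apply $\RHom_S({-},D)$ to obtain a distinguished triangle
$$
 F\overset\phi\rarrow\widehat M\oplus\widehat M[-1]\rarrow
 \RHom_S(P,D)\rarrow F[1].
$$
 Its third term has finite injective dimension, and the total cohomology
of $F$ has finite length.

 Now view $F$ as a complex over~$R$.
 Its total cohomology still has finite length, and $S\ot_RF\simeq F$.
 The $R$-module $\Hom_{\Dfg(R)}(F,\,M\oplus M[-1])$ has finite length,
so it does not change under $S\ot_R{-}$.
 By flat base change, $\phi=S\ot_R\phi_0$ for some morphism
$\phi_0\colon F\rarrow M\oplus M[-1]$.
 The cone of~$\phi_0$ has finite injective dimension by
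Lemma~\ref{flat-lemma}.
\end{proof}

\begin{lem} \label{extension-lemma}
 Let $X$ be a Noetherian scheme, $x\in X$, and $M\in\Dfg(X)$.
 Let $\phi\colon F\rarrow M_x$ be a morphism in\/ $\Dfg(\cO_{X,x})$,
where $F$ has total cohomology of finite length.
 Then $\phi$ is isomorphic to the stalk of a morphism
$\widetilde F\rarrow M$ in\/ $\Dfg(X)$ with $\widetilde F$ supported in
$Z=\overline{\{x\}}$.
\end{lem}

\begin{proof}
 Represent $F$ by a finite complex of modules of finite length, and
$M$ by a bounded below complex $J$ of injective quasi-coherent sheaves.
 Then $\phi$ is represented by a map of complexes $F\rarrow J_x$.
 Its image lies in $J'_x$, where $J'\subset J$ is the subcomplex of
sections supported in~$Z$.

 Let $j\colon\Spec\cO_{X,x}\rarrow X$ be the natural morphism, and
let $G$ be the fiber product of $j_*F$ and $J'$ over $j_*J'_x$.
 This is a complex of quasi-coherent sheaves supported in~$Z$, with
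$G_x=F$.
 Choose coherent subsheaves $G_0^n\subset G^n$ with the stalks $F^n$,
taking $G_0^n=0$ when $F^n=0$.
 The subcomplex $\widetilde F\subset G$ with the terms
$G_0^n+d(G_0^{n-1})$, together with its map to~$J$, is as required.
\end{proof}

\begin{thm} \label{existence-thm}
 A Noetherian scheme $X$ is quasi-acceptable if and only if there is
a complex $C\in\Dfg(X)$ all of whose stalks are nonzero and have finite
injective dimension.
 In particular, a ring of finite Krull dimension is quasi-acceptable if
and only if it has a twisted dualizing complex.
\end{thm}

\begin{proof}
 Suppose that $C$ exists.
 Then~(G2) follows from Lemma~\ref{generic-lemma}.
 For $x\in X$, the completion of $C_x$ has finite injective dimension by
Lemma~\ref{flat-lemma}, and so do all its localizations.
 The same lemma, applied at each prime of $\widehat{\cO_{X,x}}$, now
yields~(G1).

 Conversely, let $X$ be quasi-acceptable.
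 Call $M\in\Dfg(X)$ \emph{admissible} if its stalks at the generic points
of the irreducible components of $X$ are nonzero and have finite
injective dimension.
 Admissible complexes exist.
 Indeed, the local ring at a generic point is Artinian, so the injective
hull of its residue field has finite length.
 Extend these modules by Lemma~\ref{extension-lemma} (with $M=0$) and
take the direct sum.

 The sets $\Inf(M)$ are closed by Proposition~\ref{openness-prop}.
 As $X$ is Noetherian, there is an admissible $M$ for which $\Inf(M)$ is
minimal.
 Suppose that $\Inf(M)\ne\varnothing$, and let $x$ be the generic point
of one of its irreducible components.
 Then Lemma~\ref{local-lemma} applies to~$M_x$.
 Extend the resulting morphism by Lemma~\ref{extension-lemma} to
a morphism $\widetilde F\rarrow M\oplus M[-1]$, and let $M'$ be its cone.

 Outside of $\overline{\{x\}}$ we have $M'\simeq M\oplus M[-1]$.
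 Since $\overline{\{x\}}\subset\Inf(M)$, the complex $M'$ is admissible
and $\Inf(M')\subset\Inf(M)$.
 But $x\notin\Inf(M')$ by construction, which contradicts the minimality.
 Thus $\Inf(M)=\varnothing$.
 The support of $M$ is closed and contains all the generic points, so we
can take $C=M$.

 If $X=\Spec R$ has finite dimension, then the injective dimensions of
the stalks of $C$ are uniformly bounded.
 So the minimal injective resolution of $C$ is a twisted dualizing complex.
\end{proof}

\begin{cor} \label{examples-cor}
\textup{(a)} A local ring $R$ is quasi-acceptable if and only if
the homomorphism $R\rarrow\widehat R$ has Gorenstein fibers. \par
\textup{(b)} If $R$ is quasi-acceptable of finite Krull dimension, then
so is every module-finite commutative $R$-algebra~$R'$.
\end{cor}

\begin{proof}
 Part~(a): the ring $\widehat R$ has a dualizing complex, so it is
quasi-acceptable, and Lemma~\ref{descent-lemma} applies.

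 Part~(b): let $C$ be a twisted dualizing complex for~$R$.
 Then $C'=\Hom_R(R',C)$ satisfies~(i--ii) over~$R'$.
 Let $\p'\subset R'$ be a prime over $\p\subset R$.
 The complex $\Hom_{R'}(R'/\p',C')_\p=\Hom_{R_\p}(k(\p'),C_\p)$ is not
acyclic.
 It consists of $k(\p')$-vector spaces, so it coincides with its
localization at~$\p'$.
 Hence $C'_{\p'}$ is not acyclic.
\end{proof}

\Section{Derived Azumaya Algebras and Duality}

 From now on, $R$ has finite Krull dimension.

 Following To\"en~\cite{To}, a DG-algebra $E$ over $R$ is called
a \emph{derived Azumaya algebra} if $E$ is a compact generator of
$\sD(R\modl)$ and the natural map
\begin{equation} \label{azumaya-map}
 E\ot_R^{\mathbb L}E^\rop\rarrow\RHom_R(E,E)
\end{equation}
is a quasi-isomorphism.
 The compact generators of $\sD(R\modl)$ are the perfect complexes with
full support~\cite{Nee}.
 The endomorphism DG-algebra of any such complex is a derived Azumaya
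algebra.
 We denote by $\Dfg(E)$ the derived category of left DG-modules over $E$
whose total cohomology is finitely generated over~$R$.

\begin{lem} \label{smooth-lemma}
 Let $E$ be a derived Azumaya algebra.
 Then every DG-module $N$ over $E$ belongs to the thick subcategory of\/
$\sD(E\modl)$ generated by $E\ot_R^{\mathbb L}N$.
\end{lem}

\begin{proof}
 Put $E^e=E\ot_R^{\mathbb L}E^\rop$.
 By derived Morita theory~\cite{Kel} and~\eqref{azumaya-map}, there is
an equivalence $\sD(R\modl)\simeq\sD(E^e\modl)$ taking $R$ to
the bimodule~$E$.
 So this bimodule is compact, that is, it lies in the thick subcategory
generated by~$E^e$.
 Apply the functor ${-}\ot_E^{\mathbb L}N$.
\end{proof}

 Let $C$ be a twisted dualizing complex, and put $E=\Hom_R(C,C)$.
 Recall that $\Hom_R(I,J)$ is flat for injective modules $I$ and~$J$.
 More precisely, for every finite complex of finitely generated modules
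$M$ and every complex of injective modules $J$, there is a natural
isomorphism
\begin{equation} \label{evaluation}
 M\ot_R\Hom_R(C,J)\simeq\Hom_R(\Hom_R(M,C),J).
\end{equation}
 If $C'\in\Dfg(R)$ is a finite complex of injective modules, then
$\Hom_R(C',C)$ is a finite complex of flat modules with finitely
generated cohomology.
 Hence it is perfect.

\begin{prop} \label{azumaya-prop}
 The DG-algebra $E=\Hom_R(C,C)$ is a derived Azumaya algebra.
\end{prop}

\begin{proof}
 We have just seen that $E$ is perfect.
 It has full support, since $C$ does.
 Both sides of~\eqref{azumaya-map} commute with flat base change.
 So it suffices to check the condition over the completion $S$ of $R$ at
each maximal ideal.

 The DG-algebra $S\ot_RE$ is the derived endomorphism algebra of
$S\ot_RC$.
 The latter complex has full support, and it has finite injective
dimension by Lemma~\ref{flat-lemma}.
 Thus $S\ot_RC\simeq P\ot_SD$, where $D$ is a dualizing complex for $S$
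and $P$ is perfect with full support.
 By the condition~(iii) for~$D$, the derived endomorphism algebra of
$P\ot_SD$ is quasi-isomorphic to that of~$P$.
\end{proof}

\begin{thm} \label{duality-thm}
 The functors $\Delta=\Hom_R({-},C)$ and $\Delta'=\RHom_E({-},C)$ are
mutually inverse $R$-linear anti-equivalences between\/ $\Dfg(R)$ and\/
$\Dfg(E)$.
\end{thm}

\begin{proof}
 The two functors are adjoint on the right, as functors between
the unbounded derived categories, and $\Delta$ takes $\Dfg(R)$
into $\Dfg(E)$.

 Let $M$ be a finite complex of finitely generated $R$-modules and
$N=E\ot_RM$.
 Then $\Delta'(N)=\Hom_R(M,C)\in\Dfg(R)$.
 The adjunction morphism $N\rarrow\Delta\Delta'(N)$ is
the isomorphism~\eqref{evaluation} for $J=C$.
 By Lemma~\ref{smooth-lemma}, both conclusions extend to all
$N\in\Dfg(E)$.

 It follows that, for $M\in\Dfg(R)$, the functor $\Delta$ annihilates
the cone $M'\in\Dfg(R)$ of the adjunction morphism
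$M\rarrow\Delta'\Delta(M)$.
 For any prime~$\p$ with the residue field $k=k(\p)$, we have
$$
 0=\RHom_{R_\p}(k,\Delta(M')_\p)\simeq
 \Hom_k(k\ot_R^{\mathbb L}M',\,\RHom_{R_\p}(k,C_\p)).
$$
 As $C_\p\ne0$, we get $k\ot_R^{\mathbb L}M'=0$, and so $M'_\p=0$.
 Thus $M'=0$.
\end{proof}

\begin{cor} \label{duality-cor}
 The ring $R$ is quasi-acceptable if and only if there is an $R$-linear
triangulated anti-equivalence $\Theta\colon\Dfg(E)\rarrow\Dfg(R)$ for
some derived Azumaya $R$-algebra~$E$.
 In this case, $\Theta(E)$ is quasi-isomorphic to a twisted dualizing
complex.
\end{cor}

\begin{proof}
 The ``only if'' follows from Theorems~\ref{existence-thm}
and~\ref{duality-thm} and Proposition~\ref{azumaya-prop}.
 Conversely, put $C=\Theta(E)$.
 Given a prime~$\p$, write $R/\p\simeq\Theta(N)$.
 Then $\Ext^i_R(R/\p,C)\simeq H^i(N)$ vanishes for $i\gg0$, so $C_\p$
has finite injective dimension.
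 The $R$-module of endomorphisms of $C$ is $H^0(E)$.
 It has full support, hence so does~$C$.
 It remains to apply Theorem~\ref{existence-thm}.
\end{proof}

\Section{The Obstruction Class}

 Two DG-algebras over $R$ are \emph{Morita equivalent} if the derived
tensor product with some DG-bimodule over~$R$ is an equivalence of their
derived categories.
 The Morita classes of derived Azumaya algebras form a group $\dBr(R)$,
whose zero element is the class of~$R$.
 We use two theorems of To\"en~\cite{To} (see also~\cite{AG}).
\begin{enumerate}
\item[(T1)] Every element of $\dBr(R)$ vanishes over some faithfully
flat \'etale $R$-algebra.
\item[(T2)] There is an isomorphism
$\dBr(R)\simeq H^1_\et(\Spec R,\boZ)\times H^2_\et(\Spec R,\Gm)$,
compatible with base change.
\end{enumerate}

\begin{thm} \label{obstruction-thm}
 Let $R$ be a quasi-acceptable ring of finite Krull dimension. \par
\textup{(a)} The class $\beta(R)\in\dBr(R)$ of the algebra
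$\Hom_R(C,C)$ does not depend on the twisted dualizing complex~$C$. \par
\textup{(b)} Let $R\rarrow R'$ be a flat homomorphism with Gorenstein
fibers, where $R'$ has finite Krull dimension.
 Then $R'$ is quasi-acceptable, and $\beta(R')$ is the image
of~$\beta(R)$. \par
\textup{(c)} The ring $R$ has a dualizing complex if and only if
$\beta(R)=0$.
\end{thm}

\begin{proof}
 Part~(a): let $C'$ be another twisted dualizing complex.
 The DG-module $\Delta(C')=\Hom_R(C',C)$ is perfect over~$R$.
 By Lemma~\ref{smooth-lemma}, it belongs to the thick subcategory
generated by $E=\Delta(C)$.
 By Theorem~\ref{duality-thm}, the complex $C'$ belongs to the thick
subcategory generated by~$C$.
 By symmetry, $C$ and $C'$ generate the same thick subcategory.
 Hence the bimodule $\Hom_R(C',C)$ provides a Morita equivalence between
their endomorphism algebras~\cite{Kel}.

 Part~(b): by Lemma~\ref{flat-lemma}, the complex $R'\ot_RC$ is
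quasi-isomorphic to a twisted dualizing complex for~$R'$.
 Its derived endomorphism algebra is $R'\ot_RE$.

 Part~(c): a dualizing complex is a twisted dualizing complex with
$E\simeq R$.
 Conversely, suppose that $P\ot^{\mathbb L}_R{-}\colon\sD(R\modl)\rarrow
\sD(E\modl)$ is an equivalence for some DG-module~$P$.
 Then $P$ and $E$ generate the same thick subcategory of $\sD(E\modl)$.
 So $P$ is a compact generator of $\sD(R\modl)$, and the equivalence
restricts to $\Dfg(R)\simeq\Dfg(E)$.
 Composing it with~$\Delta'$, we obtain an $R$-linear
anti-equivalence $\Theta$ of $\Dfg(R)$ with itself.
 By Corollary~\ref{duality-cor}, the complex $D=\Theta(R)$ can be chosen
to satisfy~(i--ii).
 The condition~(iii) holds because $\Theta$ is fully faithful and
$R$-linear.
\end{proof}

 A ring with a dualizing complex has finite Krull
dimension~\cite[Chapter~V]{Har}.
 So Theorems~\ref{existence-thm} and~\ref{obstruction-thm} together give
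the criterion stated in the introduction.

\begin{cor} \label{etale-cor}
 A ring $R$ of finite Krull dimension is quasi-acceptable if and only if
some faithfully flat \'etale $R$-algebra has a dualizing complex.
\end{cor}

\begin{proof}
 The ``only if'' follows from~(T1) and
Theorem~\ref{obstruction-thm}(b--c).
 The ``if'' follows from Theorem~\ref{existence-thm} and
Lemma~\ref{descent-lemma}.
\end{proof}

\begin{cor} \label{henselian-cor}
 For a Henselian local ring $R$, the following conditions are
equivalent: \par
\textup{(a)} the homomorphism $R\rarrow\widehat R$ has Gorenstein
fibers; \par
\textup{(b)} $R$ has a dualizing complex; \par
\textup{(c)} $R$ is a quotient of a Gorenstein local ring.
\end{cor}

\begin{proof}
 The equivalence of~(b) and~(c) is Kawasaki's theorem~\cite{Kaw},
and~(b) implies~(a) by Theorem~\ref{existence-thm}.
 Assume~(a).
 Then $R$ is quasi-acceptable by Corollary~\ref{examples-cor}(a).
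 The image of $\beta(R)$ in $\dBr(\widehat R)$ is $\beta(\widehat R)=0$.
 Hence $\beta(R)$ vanishes over the residue field~$k$.
 For a Henselian local ring, the restriction maps
$H^i_\et(\Spec R,G)\rarrow H^i_\et(\Spec k,G)$ are bijective for
$i\ge1$ and $G=\boZ$ or $\Gm$ \cite[Th\'eor\`eme~11.7]{Gr}.
 By~(T2), we get $\beta(R)=0$.
\end{proof}

\Section{Covariant Duality}

 We keep the notation $C$ and $E=\Hom_R(C,C)$.
 In this section, all tensor products and Homs are taken over~$R$.

 The coderived category $\sD^\co(R\modl)$ is equivalent to the homotopy
category $\Hot(R\modl_\inj)$ of complexes of injective
modules~\cite[Proposition~7.1]{Pps}.
 A complex of flat modules $F$ is \emph{pure acyclic} if $M\ot F$ is
acyclic for every finitely generated module~$M$.
 Since $R$ has finite Krull dimension, flat $R$-modules have finite
projective dimension~\cite{RG}.
 Therefore $\sD^\ctr(R\modl)$ is the quotient of the homotopy category
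of complexes of flat modules by the pure acyclic
complexes~\cite[Examples~2.6(2) and Proposition~7.2]{Pps}.

 By analogy with~\cite[Proposition~9.4(b)]{Pps}, we define
the \emph{semicontraderived category} $\sD^\sictr_R(\modr E)$ as
follows.
 Take the homotopy category of right DG-modules over $E$ with $R$-flat
terms, and pass to the quotient by those which are pure acyclic over~$R$.

 For a right DG-module $F$ and a left DG-module $L$ over~$E$, let
$$
 B(F,L)=\bigoplus\nolimits_{n\ge0}(F\ot E^{\ot n}\ot L)[n]
$$
be the two-sided bar construction.
 It has an exhaustive, termwise split filtration by the subcomplexes
$n\le N$.
 The augmentation $\pi_F\colon B(F,E)\rarrow F$ is a morphism of right
DG-modules and a homotopy equivalence over~$R$.

 For a complex of injective modules $J$ and an $R$-flat right
DG-module~$F$, put
$$
 \Psi(J)=\Hom(C,J)\quad\text{and}\quad\Phi(F)=B(F,C).
$$
 Then $\Psi(J)$ is an $R$-flat right DG-module, and $\Phi(F)$ is
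a complex of injective modules.
 Evaluation provides natural morphisms
$$
 \epsilon_J\colon\Phi\Psi(J)\rarrow J\quad\text{and}\quad
 \eta_F\colon B(F,E)\rarrow\Psi\Phi(F),
$$
which satisfy $\Psi(\epsilon_J)\circ\eta_{\Psi(J)}=\pi_{\Psi(J)}$.

 We will often use that $\Hom(N,J)$ is acyclic whenever $N$ is a finite
acyclic complex and $J$ is a complex of injective modules.

\begin{lem} \label{unit-lemma}
 The cone of~$\eta_F$ is pure acyclic.
\end{lem}

\begin{proof}
 For a finite complex of $R$-modules $N$, consider the natural map
$$
 \eta_N\colon B(F,\Hom(N,C))\rarrow\Hom(N,B(F,C)).
$$
 It is an isomorphism if the terms of $N$ are finitely generated.
 If $N$ is acyclic, then both sides are acyclic.
 Indeed, the right-hand side is a Hom into a complex of injective modules.
 The left-hand side is filtered by tensor products of complexes of flat
modules with the finite acyclic complex $\Hom(N,C)$.
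 Thus $\eta_N$ is a quasi-isomorphism for every finite complex $N$ with
finitely generated cohomology.

 For a finitely generated module~$M$, the isomorphism~\eqref{evaluation}
identifies $M\ot\eta_F$ with $\eta_N$ for $N=\Hom(M,C)$.
\end{proof}

\begin{lem} \label{conservative-lemma}
 If $\Psi(J)$ is pure acyclic, then $J$ is contractible.
\end{lem}

\begin{proof}
 The finite complexes $N\in\Dfg(R)$ for which $\Hom(N,J)$ is acyclic form
a thick subcategory $\mathsf T\subset\Dfg(R)$.
 By~\eqref{evaluation}, it contains $N=\Hom(R/\p,C)$ for every
prime~$\p$.

 We show by Noetherian induction that $R/\p\in\mathsf T$.
 So assume that $\mathsf T$ contains $R/\q$ for all $\q\supsetneq\p$.
 The complex $N$ consists of $R/\p$-modules, and $H^*(N)_\p\ne0$.
 Choose homogeneous cocycles in $N$ representing a basis of $H^*(N)_\p$.
 They define a morphism $L\rarrow N$, where $L$ is a nonempty finite
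direct sum of shifts of~$R/\p$.
 Its cone is supported in $V(\p)\setminus\{\p\}$, so it belongs
to~$\mathsf T$.
 Hence $L\in\mathsf T$, and so $R/\p\in\mathsf T$.

 Consequently, $\Hom(R/\mathfrak a,J)$ is acyclic for all
ideals~$\mathfrak a$.
 So $J$ is acyclic, and its modules of cocycles are injective by Baer's
criterion.
\end{proof}

\begin{thm} \label{covariant-thm}
 Let $R$ be a quasi-acceptable ring of finite Krull dimension, $C$
a twisted dualizing complex, and $E=\Hom_R(C,C)$.
 Then $\Psi$ and $\Phi$ induce mutually inverse triangulated equivalences
$$
 \sD^\co(R\modl)\simeq\Hot(R\modl_\inj)\simeq\sD^\sictr_R(\modr E).
$$
\end{thm}

\begin{proof}
 By Lemma~\ref{unit-lemma}, the morphisms $\pi_F$ and $\eta_F$ provide
a natural isomorphism $F\simeq\Psi\Phi(F)$ in the semicontraderived
category.
 If $F$ is pure acyclic, it follows from Lemma~\ref{conservative-lemma}
that $\Phi(F)$ is contractible.
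 So $\Phi$ descends to the quotient category.

 The identity $\Psi(\epsilon_J)\circ\eta_{\Psi(J)}=\pi_{\Psi(J)}$ shows
that $\Psi(\epsilon_J)$ has a pure acyclic cone.
 By Lemma~\ref{conservative-lemma} again, $\epsilon_J$ is a homotopy
equivalence.
\end{proof}

\Section{Gorenstein Injective Modules}

 Call a complex of injective $R$-modules $T$ \emph{inj-acyclic} if
$\Hom_R(I,T)$ is acyclic for every injective module~$I$.
 It is \emph{totally acyclic} if it is both acyclic and inj-acyclic.
 The \emph{Gorenstein injective} modules are the modules of cocycles of
totally acyclic complexes~\cite{EJ}.
 Such a module $G$ satisfies $\Ext^1_R(I,G)=0$ for all injective~$I$.
 Hence an acyclic complex of injective modules is totally acyclic if and
only if all its modules of cocycles are Gorenstein injective.

 The \emph{Gorenstein flat} modules are the modules of cocycles of
acyclic complexes of flat modules $F$ such that $I\ot_RF$ is acyclic for
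all injective~$I$.
 We write $M^+=\Hom_\boZ(M,\boQ/\boZ)$.

\begin{prop} \label{sufficiency-prop}
 Let $C$ be a twisted dualizing complex for $R$, and let $C_0\subset C$
be a quasi-isomorphic subcomplex of finitely generated modules. \par
\textup{(a)} A complex of injective modules $T$ is inj-acyclic if and
only if\/ $\Hom_R(C_0,T)$ is acyclic. \par
\textup{(b)} Gorenstein injective $R$-modules are preserved by
localizations, direct sums, and filtered inductive limits.
 Their character modules are Gorenstein flat, and every $R$-module has
a Gorenstein injective cover.
\end{prop}

\begin{proof}
 Part~(a): the complexes $\Hom_R(C,T)$ and $\Hom_R(C_0,T)$ are
quasi-isomorphic.
 The ``only if'' is clear, since $C$ is a finite complex of injective
modules.

 Conversely, suppose that $\Hom_R(C,T)$ is acyclic.
 Let $F$ be a finite complex of flat modules, and choose
a quasi-isomorphism $P\rarrow F$ from a finite complex of projective
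modules.
 Then $\Hom_R(F\ot_RC,\,T)$ is quasi-isomorphic to
$\Hom_R(P,\Hom_R(C,T))$, so it is acyclic.
 By Theorem~\ref{covariant-thm}, an injective module $I$ is homotopy
equivalent to $\Phi\Psi(I)$.
 The latter complex is the union of a termwise split sequence of
subcomplexes with successive quotients of the form $F\ot_RC$.
 Therefore $\Hom_R(\Phi\Psi(I),T)$ is the limit of a sequence of
surjections between acyclic complexes, and so it is acyclic.

 Part~(b): the functor $\Hom_R(C_0,{-})$ commutes with direct sums and
localizations, and a localization of $C$ is a twisted dualizing complex
for the localized ring.
 So the assertions about direct sums and localizations follow from~(a).

 If $T$ is totally acyclic, then
$\Hom_R(C_0,T^{++})=\Hom_R(C_0,T)^{++}$ is acyclic.
 By~(a), the complex $(I\ot_RT^+)^+=\Hom_R(I,T^{++})$ is acyclic for all
injective~$I$.
 Thus the character modules of Gorenstein injective modules are
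Gorenstein flat.
 Over a commutative Noetherian ring, this property implies that
the class of Gorenstein injective modules is closed under filtered
inductive limits and is covering, by the main theorem of~\cite{EI}.
\end{proof}

 For the converse, we need to detect infinite injective dimension in
a completion by means of modules of finite length.

\begin{lem} \label{finite-length-lemma}
 Let $R$ be a local ring, $M\in\Dfg(R)$, and $s\in R$.
 Suppose that $\widehat M=\widehat R\ot_RM$ has infinite injective
dimension at a prime $\Q\subset\widehat R$ not containing~$s$.
 Then there is an $R$-module $Y$ of finite length such that
$s\Ext^i_R(Y,M)\ne0$ for infinitely many~$i$.
\end{lem}

\begin{proof}
 The set $\Inf(\widehat M)$ is stable under specialization.
 So we can assume $\Q$ to be maximal among the primes not containing~$s$.
 Put $\overline S=\widehat R/\Q$ and
$H^i=\Ext^i_{\widehat R}(\overline S,\widehat M)$.
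 Then $H^i_\Q\ne0$ for infinitely many~$i$.
 For a module $Y$ of finite length, we have
$\Ext^*_R(Y,M)=\Ext^*_{\widehat R}(Y,\widehat M)$.

 If $s$ is a unit, then $\overline S$ is the residue field, and we take
$Y=\overline S$.
 Otherwise, $\overline S$ is a local domain which is not a field, while
$\overline S[s^{-1}]$ is a field.
 So $\dim\overline S=1$, and $Y=\overline S/s^2\overline S$ has finite
length.
 The module $H^i/s^2H^i$ embeds into $\Ext_R^{i+1}(Y,M)$.
 If $s$ annihilates it, then $sH^i=s^2H^i$.
 By Nakayama's lemma this gives $sH^i=0$, and hence $H^i_\Q=0$.
\end{proof}

\begin{lem} \label{tail-lemma}
 Let $(R,\m,k)$ be a local ring and $Y$ a module of finite length.
 Then there is a complex of flat modules $G$ such that \par
\textup{(a)} for every finite complex of finitely generated modules $M$,
$$
 H^n(G\ot_RM)\simeq\prod\nolimits_{i\ge0}\Ext_R^{n+i}(Y,M)\Big/
 \bigoplus\nolimits_{i\ge0}\Ext_R^{n+i}(Y,M);
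$$
\par
\textup{(b)} $G\ot_RI$ is acyclic for every injective module~$I$.
\end{lem}

\begin{proof}
 Let $P$ be a resolution of $Y$ by finitely generated free modules, and
$P^*=\Hom_R(P,R)$.
 Put $G=\prod_{i\ge0}P^*[i]\big/\bigoplus_{i\ge0}P^*[i]$.
 The terms of $G$ are filtered inductive limits of products of free
modules, so they are flat.
 Part~(a) holds because ${-}\ot_RM$ commutes with products.

 In part~(b) we can assume that $I$ is the injective hull of $R/\fr$ for
a prime~$\fr$.
 If $\fr\ne\m$, choose $t\in\m\setminus\fr$ with $tY=0$.
 Multiplication by~$t$ is null-homotopic on $P$, hence on~$G$, and it is
invertible on~$I$.
 So $G\ot_RI$ is contractible.

 Let $\fr=\m$, and let $K$ be the Koszul complex on generators of~$\m$.
 Then $K\ot_RI$ is a finite complex of injective modules with cohomology
of finite length.
 By~(a), applied to a quasi-isomorphic subcomplex of finitely generated
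modules, $G\ot_RK\ot_RI$ is acyclic.
 The cohomology of $G\ot_RI$ is $\m$-power torsion, so it vanishes too.
\end{proof}

\begin{prop} \label{necessity-prop}
 If $R$ is not quasi-acceptable, then there are a prime~$\q$ and
an inj-acyclic complex $T$ over $R$ such that $T_\q$ is not inj-acyclic
over~$R_\q$.
\end{prop}

\begin{proof}
 If~(G1) fails, choose a prime~$\q$ over which some map
$R_\p\rarrow\widehat{R_\p}$ has a non-Gorenstein fiber.
 Otherwise, choose a prime~$\q$ for which~(G2) fails.
 The tensor product of the injective hull of $R/\q$ with the Koszul
complex on generators of~$\q$ is a nonzero object of $\Dfg(R_\q)$.
 It has finite injective dimension and total cohomology of finite length.
 By Lemma~\ref{extension-lemma}, it is isomorphic to $M_\q$ for a finite
complex of finitely generated $R$-modules~$M$.

 For every $s\notin\q$, there are primes $\p\subset R$ and
$\Q\subset\widehat{R_\p}$ with $s\notin\Q$ such that
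$\widehat{R_\p}\ot_RM$ has infinite injective dimension at~$\Q$.
 In the first case, take for $\Q$ a non-Gorenstein point of the fiber
and use Lemma~\ref{flat-lemma}.
 In the second case, Lemma~\ref{generic-lemma} provides a prime
$\p\in\Inf(M)$ with $s\notin\p$, and we take the maximal ideal for~$\Q$.

 Apply Lemmas~\ref{finite-length-lemma} and~\ref{tail-lemma} over
the ring~$R_\p$.
 We obtain a complex $G_s$ of flat $R_\p$-modules, hence of flat
$R$-modules, with two properties.
 The complex $G_s\ot_RI=G_s\ot_{R_\p}I_\p$ is acyclic for every injective
$R$-module~$I$, and $sH^0(G_s\ot_RM)\ne0$.

 Put $T=\prod_{s\notin\q}G_s^+$.
 This is an inj-acyclic complex, and
$$
 H^0\Hom_R(M,T)=\prod\nolimits_{s\notin\q}H^0(G_s\ot_RM)^+.
$$
 Choose in each factor an element $\chi_s$ with $s\chi_s\ne0$.
 The element $(\chi_s)$ is not annihilated by any $s\notin\q$.
 Hence $\Hom_{R_\q}(M_\q,T_\q)=\Hom_R(M,T)_\q$ is not acyclic.
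 As $M_\q$ has a finite injective resolution, $T_\q$ is not inj-acyclic.
\end{proof}

 It remains to make $T$ acyclic.
 For this we use a complex over the ring $\Lambda=\boZ[x,y]/(x,y)^2$
which is acyclic but not totally acyclic, in the spirit of the examples
in~\cite{IK}.
 Put $\Lambda^*=\Hom_\boZ(\Lambda,\boZ)$.

\begin{lem} \label{lambda-lemma}
 There is a complex of free $\Lambda$-modules $V$ such that $V$ is
contractible over\/~$\boZ$, while $\Lambda^*\ot_\Lambda V$ is homotopy
equivalent over\/ $\boZ$ to a complex with zero differential whose terms
are nonzero free abelian groups.
\end{lem}

\begin{proof}
 Let $W$ be a free abelian group of countably infinite rank, and choose
an isomorphism $(\xi,\zeta)\colon W\rarrow W\oplus W$.
 Put $V^n=\Lambda\ot_\boZ W$ for all $n\in\boZ$, with
$$
 d(\lambda\ot w)=x\lambda\ot\xi(w)+y\lambda\ot\zeta(w).
$$
 The differential maps $1\ot W$ isomorphically onto $(x,y)\ot W$ and
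annihilates the latter subgroup.
 So $V$ is contractible over~$\boZ$.

 Let $1^*$, $x^*$, $y^*$ be the dual basis of~$\Lambda^*$.
 The differential of $\Lambda^*\ot_\Lambda V$ annihilates $1^*\ot W$ and
takes $x^*\ot w+y^*\ot w'$ to $1^*\ot(\xi(w)+\zeta(w'))$.
 The map $(w,w')\longmapsto\xi(w)+\zeta(w')$ is a split surjection with
a nonzero kernel, and the second assertion follows.
\end{proof}

\begin{thm} \label{gorenstein-thm}
 Let $R$ be a ring of finite Krull dimension, and
$R_2=R[x,y]/(x,y)^2$.
 The following conditions are equivalent: \par
\textup{(a)} $R$ is quasi-acceptable; \par
\textup{(b)} the assertions of Proposition~\textup{\ref{sufficiency-prop}(b)}
hold over every module-finite commutative $R$-algebra; \par
\textup{(c)} direct sums of Gorenstein injective $R_2$-modules are
Gorenstein injective; \par
\textup{(d)} the localization of any Gorenstein injective $R_2$-module
at any prime ideal is Gorenstein injective over the local ring.
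\end{thm}

\begin{proof}
 The implication (a)\,$\Rightarrow$\,(b) follows from
Corollary~\ref{examples-cor}(b), Theorem~\ref{existence-thm}, and
Proposition~\ref{sufficiency-prop}.
 The implication (b)\,$\Rightarrow$\,(c) is obvious.

 (c)\,$\Rightarrow$\,(d).
 By~(c), totally acyclic complexes over $R_2$ are closed under direct
sums.
 They are also closed under cones and direct summands.
 Let $T'$ be such a complex, $A$ a localization of~$R_2$, and
$P\rarrow A$ a finite projective resolution over~$R_2$.
 Then $P\ot_{R_2}T'$ is totally acyclic.
 A short exact sequence of flat modules becomes termwise split after
tensoring with~$T'$.
 Hence $P\ot_{R_2}T'\rarrow A\ot_{R_2}T'$ is a homotopy equivalence.
 So $A\ot_{R_2}T'$ is totally acyclic over~$R_2$.
 It is then totally acyclic over~$A$, since injective $A$-modules are
injective over~$R_2$.

 (d)\,$\Rightarrow$\,(a).
 Suppose that $R$ is not quasi-acceptable.
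 Take $\q$ and $T$ from Proposition~\ref{necessity-prop} and $V$ from
Lemma~\ref{lambda-lemma}.
 Then $T'=\Hom_\boZ(V,T)$ is a complex of injective modules over
$R_2=\Lambda\ot_\boZ R$.
 It is acyclic, because $V$ is contractible over~$\boZ$.

 Every injective $R_2$-module is a direct summand of
$\Lambda^*\ot_\boZ I$ for an injective $R$-module~$I$, and
$$
 \Hom_{R_2}(\Lambda^*\ot_\boZ I,\,T')=\Hom_R(I,T''),
$$
where
$T''=\Hom_\Lambda(\Lambda^*,T')=\Hom_\boZ(\Lambda^*\ot_\Lambda V,\,T)$.
 Over~$R$, the complex $T''$ is homotopy equivalent to a product of
shifts of~$T$, in which $T$ itself occurs as a factor.
 Thus $T'$ is totally acyclic.

 The ring $(R_2)_\q$ is the localization of $R_2$ at the unique prime
over~$\q$.
 The $\Lambda$-module $\Lambda^*$ is finitely presented.
 So, for an injective $R_\q$-module~$I$, we have
$$
 \Hom_{(R_2)_\q}(\Lambda^*\ot_\boZ I,\,T'_\q)=\Hom_{R_\q}(I,T''_\q).
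$$
 Up to homotopy, this complex contains $\Hom_{R_\q}(I,T_\q)$ as a direct
summand, so it is not acyclic for some~$I$.
 Hence $T'_\q$ is not totally acyclic.
 One of its modules of cocycles is not Gorenstein injective,
contrary to~(d).
\end{proof}

\begin{ex} \label{counterexample}
 Let $k$ be a field.
 By a theorem of Lech~\cite{Lech}, a complete local ring of positive
depth containing a field is the completion of a Noetherian local domain.
 Let $R$ be a local domain with the completion $k[[t,u,v]]/(u,v)^2$.
 The local ring of the completion at its minimal prime $(u,v)$ is not
Gorenstein, so $R$ does not satisfy~(G1).
 (The first domains with a non-Gorenstein formal fiber were constructed
by Ferrand and Raynaud~\cite{FR}.)

 Then $R_2=R[x,y]/(x,y)^2$ is a one-dimensional Cohen--Macaulay local
ring.
 By Theorem~\ref{gorenstein-thm}, the class of Gorenstein injective
$R_2$-modules is not closed under direct sums, hence not under filtered
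inductive limits.
 There is a Gorenstein injective $R_2$-module whose localization at
the minimal prime is not Gorenstein injective.
 A precovering class closed under direct summands is closed under direct
sums, so some $R_2$-module has no Gorenstein injective precover.
 Finally, by the theorem of~\cite{EI} quoted above, there is a Gorenstein
injective $R_2$-module whose character module is not Gorenstein flat.
\end{ex}

\bigskip
\end{document}
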